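# Steinberg multiplicities in all degrees and the top cohomology of congruence subgroups of $\mathrm{SL}_n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the multiplicity of the Steinberg representation in $H^q(\Gamma_n(\mathfrak p);\mathbb C)$, for every number field $F$, prime $\mathfrak p$, rank $n$ and degree $q$, in terms of cuspidal cohomology. This corrects and extends the multiplicity theorems stated by Scalamandre. We also determine the whole top-degree cohomology of every congruence subgroup of $\mathrm{SL}_n(F)$. If $F$ has infinitely many units, it is the top homology of the quotient of the Tits building. Otherwise the only further input is cusp forms on $\mathrm{GL}_2$ and, for $F=\mathbb Q$, on $\mathrm{GL}_3$.

## 1. Introduction

Let $F$ be a number field with ring of integers $\mathcal O$, class number $h$, $r$ real and $s$ complex places, and unit rank $u=r+s-1$. All (co)homology is over $\mathbb C$. Let $n\ge2$, let $\mathcal T_n$ be the Tits building of $F^n$, and put $\mathrm{St}_n(F)=\tilde H_{n-2}(\mathcal T_n)$. For an arithmetic group $\Gamma\subset \mathrm{SL}_n(F)$, Borel and Serre [BS] proved
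$$H^{\nu-i}(\Gamma)\cong H_i(\Gamma;\mathrm{St}_n(F)),\qquad \nu=r\tbinom{n+1}2+sn^2-n-u .$$
This gives the *Lee–Szczarba map*
$$H^\nu(\Gamma)\longrightarrow \tilde H_{n-2}(\Gamma\backslash\mathcal T_n).\tag{1}$$

Let $\mathfrak p$ be a prime with residue field $\kappa$, and let $\Gamma_n(\mathfrak p)$ be the kernel of $\mathrm{SL}_n(\mathcal O)\to\mathrm{SL}_n(\kappa)$. Write $m_n(i)$ for the multiplicity of $\mathrm{St}_n(\kappa)$ in $H^{\nu-i}(\Gamma_n(\mathfrak p))$.

### 1.1. Previous results

- Eisenstein cohomology was computed for $n=2$ by Harder [Ha], and for $n=3$ over $\mathbb Q$ by Lee and Schwermer [LSc]. For all $n$, Franke [F2] computed the summand containing the constant function.
- For $\Gamma_n(p)\subset\mathrm{SL}_n(\mathbb Z)$, Lee and Szczarba [LSz] proved that (1) is an isomorphism when $p=3$. Miller, Patzt and Putman [MPP] proved that this holds exactly when $p\le5$, and gave lower bounds for larger $p$. Pal [Pa] treated certain small primes of Euclidean number rings.
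- Church, Farb and Putman [CFP] proved $\dim H^\nu(\mathrm{SL}_n(\mathcal O))\ge(h-1)^{n-1}$.
- For the stabilizer $\Gamma_{0,n}(p)\subset\mathrm{SL}_n(\mathbb Z)$ of a line mod $p$, Abdelnaim [Ab] proved $H^\nu=0$ for a range of primes growing with $n$.
- At level one, Deng [De] recently announced a proof of the Church–Farb–Putman vanishing conjecture for $\mathrm{SL}_n(\mathbb Z)$. Its analogue fails for some Euclidean quadratic rings [BMP].
- Scalamandre [Sc, Theorems A and B] states that, apart from some small $n$, one always has $m_n(0)=1$, and that $m_n(1)=0$ whenever the two sides of (1) are isomorphic for $\Gamma_n(\mathfrak p)$. These statements need correction; see §1.4.

### 1.2. The multiplicity in all degrees

A composition $\mathbf n=(n_1,\dots,n_k)$ of $n$ cuts $\{1,\dots,n\}$ into consecutive blocks. A *shuffle* $(\mathbf n,w)$ consists of $\mathbf n$ and one permutation $w_\sigma\in S_n$ for each embedding $\sigma:F\to\mathbb C$, each increasing on every block. Let $\ell(w)$ be the total number of inversions. Let $V_{w,i}$ be the irreducible representation of $\prod_\sigma\mathrm{GL}_{n_i}(\mathbb C)$ with highest weights $(l-w_\sigma(l))_l$, where $l$ runs over block $i$.

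The *mean* of a block is the mean of $w_\sigma(l)$ over all $\sigma$ and all $l$ in the block. A shuffle is *sorted* if its blocks are in increasing order of their means. Ties are broken by the least value of $w_{\sigma_0}$, for one fixed $\sigma_0$.

Let $L_{a,\mathfrak c}$ be the projective $\mathcal O$-module of rank $a$ and Steinitz class $\mathfrak c$. For a finite-order character $\epsilon$ of $\mathcal O^\times$, put
$$Z_a(\mathfrak c,\epsilon,V)=\sum_j z^j\dim H^j_{\rm cusp}\big(\mathrm{GL}(L_{a,\mathfrak c});\,V\otimes\mathrm{St}_a(\kappa)\otimes\epsilon(\det)\big).$$
For $a=1$, all cohomology counts as cuspidal.

**Theorem A.** *For all $F$, $\mathfrak p$ and $n\ge 2$,*
$$(1+z)^u\sum_i m_n(i)z^i=\sum_{\epsilon^n=1}\ \sum_{(\mathbf n,w)\text{ sorted}}\ \sum_{\mathfrak c_1\cdots\mathfrak c_k=1}z^{\ell(w)+k-n}\prod_{i=1}^kZ_{n_i}(\mathfrak c_i,\epsilon,V_{w,i}).$$

**Corollary B.**

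1. *One has $m_n(i)\ge h^{n-1}\binom{(n-1)u}{i}$ for all $i$, with equality for $i<u$. In particular, $m_n(0)=h^{n-1}$ if $u>0$.*

2. *Let $F=\mathbb Q$ and $\mathfrak p=(p)$. Let $g$ be the genus of $X_0(p)$. Let $\beta_3$ and $2\beta_4$ be the Steinberg multiplicities in $H^2_{\rm cusp}(\Gamma_3(p))$ and $H^4_{\rm cusp}(\Gamma_4(p))$. Put $Q_+=1-x-gx^2-\beta_3x^3$ and $Q_-=1-gx^2$. Then*
$$m_n(0)=[x^n]\Big(\frac1{Q_+}+\frac1{Q_-}\Big),\qquad m_n(1)=[x^n]\Big(\frac{\beta_3x^3+\beta_4x^4}{Q_+^2}+\frac{\beta_4x^4}{Q_-^2}\Big).$$

3. *Let $F$ be imaginary quadratic, and put $\beta(\mathfrak c,\epsilon)=[z]\,Z_2(\mathfrak c,\epsilon,\mathbb C)$. Then $m_n(0)$ is the coefficient of $x^n[1]$ in*
$$\sum_{\epsilon^2=1}\Big(1-\sum_{\mathfrak c}\big(\delta_{\epsilon,1}\,x+\beta(\mathfrak c,\epsilon)x^2\big)[\mathfrak c]\Big)^{-1}\in\mathbb Z[\mathrm{Cl}(F)][[x]].$$

### 1.3. The whole top cohomology at every level

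Put $G_n=\mathrm{GL}_n/F$ and $K_n=\mathrm O(n)^r\times \mathrm U(n)^s$. For a compact open subgroup $U\subset G_n(\mathbb A_f)$, let $Y_U=G_n(F)\backslash G_n(\mathbb A)/K_nU$. Define
$$\mathcal M_n=\varinjlim_U H^n_c(Y_U).$$
For every congruence subgroup $\Gamma\subset\mathrm{SL}_n(F)$ there is a $U$ such that $H^\nu(\Gamma)^*$ is the part of $\mathcal M_n^U$ supported on the identity component (see §6).

Write $W_1\circ\dots\circ W_k$ for unnormalized parabolic induction over $\mathbb A_f$. Let $P_{\mathbf n}$ be the standard parabolic of type $\mathbf n$, and put
$$J_{\mathbf n}=C^\infty(P_{\mathbf n}(\mathbb A_f)\backslash G_n(\mathbb A_f)),\qquad \mathbf S_n=J_{(1^n)}\Big/\sum_{\mathbf n\neq(1^n)}J_{\mathbf n}.$$
A *letter* is one of the following representations:

- $\eta\mathbf S_m=\eta(\det)\otimes\mathbf S_m$, for $m\ge1$ and a smooth character $\eta$ of $F^\times\backslash\mathbb A_f^\times$;
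- if $u=0$, the representation $\mathcal C_2=\varinjlim H^1_{\rm cusp}(Y_U)$ of $G_2(\mathbb A_f)$;
- if $F=\mathbb Q$, the representation $\mathcal C_3=\varinjlim H^2_{\rm cusp}(Y_U)$ of $G_3(\mathbb A_f)$.

A word in these letters is *reduced* if no two adjacent letters are of the first kind with the same $\eta$.

**Theorem C.** *There is an isomorphism of $G_n(\mathbb A_f)$-modules*
$$\mathcal M_n\cong\bigoplus W_1\circ\dots\circ W_k,$$
*where the sum is over reduced words of total rank $n$. It commutes with multiplication by the functions $\eta(\det)$.*

**Corollary D.**

1. *If $u>0$, then (1) is an isomorphism for every congruence subgroup $\Gamma\subset\mathrm{SL}_n(F)$. In particular, $\dim H^\nu(\mathrm{SL}_n(\mathcal O))=(h-1)^{n-1}$.*

2. *Let $F=\mathbb Q$ and let $p$ be an odd prime. Put $b_n=\dim H^{\binom n2}(\Gamma_n(p))$, $b_1=1$, $d=\frac{p-1}2$ and $[n]!=\prod_{i=1}^n\frac{p^i-1}{p-1}$. Then*
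$$1+d\sum_{n\ge1}\frac{b_nx^n}{[n]!}=\Big(1+d\sum_{m\ge1}\frac{(-x)^m}{[m]!}-\frac{d\gamma_2x^2}{[2]!}-\frac{d\gamma_3x^3}{[3]!}\Big)^{-1},$$
*where $\gamma_2=\frac1{12}(p+2)(p-3)(p-5)$ and $\gamma_3=\dim H^2_{\rm cusp}(\Gamma_3(p))$.*

3. *One has $H^{\binom n2}(\Gamma_{0,n}(p))=0$ for all primes $p$ and all $n\ge6$.*

For $p=5$, where $\gamma_2=\gamma_3=0$, part 2 gives $b_2,b_3,b_4=11,\ 621,\ 176331$, in agreement with [MPP].

### 1.4. Relation to [Sc], and methods

By Corollary B, the equality $m_n(0)=1$ holds when $u>0$ and $h=1$. It fails whenever $h>1$. It also fails over $\mathbb Q$ for $p=11$ and all $p\ge17$, where $m_n(0)$ grows exponentially in $n$. When $u>0$, the hypothesis of [Sc, Theorem B] always holds by Corollary D, but $m_n(1)>0$.

One counterexample needs no automorphic forms. For $n=2$, the map (1) is onto, by right exactness of coinvariants. Each of the $h$ orbits of $\mathrm{SL}_2(\mathcal O)$ on $\mathbb P^1(F)$ maps onto $\mathbb P^1(\kappa)$. Hence $m_2(0)\ge h$, and $h=2$ for $F=\mathbb Q(\sqrt{10})$.

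The gap is in [Sc, §4.2]. The last column of the spectral sequence there receives differentials from all $n$ facets of the affine chamber, but the proof of the upper bound accounts for only $n-1$ of them. We use no result of [Sc].

Our tool is Franke's filtration [F1]. The idea of collapsing it by a condition at one finite place comes from [BFG]. Separating cuspidal supports by constant terms (Lemma 4.1) appears at level one over $\mathbb Q$ in [De]. The complex in §5.2 is Franke's complex of compact duals [F2]; we derive what we need about it directly. The main new step for Theorem C is Lemma 4.2, a degree bound valid at every level and over every number field.

## 2. Automorphic input

### 2.1. Cohomology

Let $\mathfrak g_n$ be the Lie algebra of $G_n(F\otimes\mathbb R)$. Write $\mathfrak g_n=\mathfrak g_n^1\oplus\mathbb R$, where $\mathfrak g^1_n$ is the kernel of $d\log|\det|$. A *module* is a $(\mathfrak g_n,K_n)\times G_n(\mathbb A_f)$-module. For a module $V$, let $H_q(V)$ be its $(\mathfrak g_n,K_n)$-homology, and let $\mathcal H^q(V)$ be the smooth dual of $H_q(V)$.

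Let $\mathcal A_n^0$ be the space of automorphic forms on $G_n(F)\backslash G_n(\mathbb A)$ whose generalized infinitesimal character is that of the trivial representation. Polynomials in $\log|\det|$ are allowed. Let $\Gamma_x$ be the arithmetic groups attached to the components of $Y_U$. Franke's comparison theorem [F1, Theorem 18], Poincaré duality and [BS] give
$$\mathcal H^q(\mathcal A_n^0)^U=H^q_c(Y_U)=\bigoplus_xH_{q-n}(\Gamma_x;\mathrm{St}_n(F))^*.\tag{2}$$
Thus $\mathcal H^q(\mathcal A^0_n)=0$ for $q<n$, and $\mathcal H^n(\mathcal A_n^0)=\mathcal M_n$.

### 2.2. Cuspidal supports

The space of automorphic forms is a direct sum $\bigoplus_\chi\mathcal A_\chi$, compatibly with constant terms [FS]. Here $\chi$ runs over multisets of cuspidal representations, not necessarily unitary, of total rank $n$.

For a cuspidal $\pi$, let $A_\sigma(\pi)$ be the multiset of entries of its infinitesimal character at $\sigma$. Let $A_\sigma(\chi)$ be the union of these over $\pi\in\chi$. The summands of $\mathcal A_n^0$ are those with
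$$A_\sigma(\chi)=\{\rho_1,\dots,\rho_n\}\ \text{ for all }\sigma,\qquad \rho_l=\tfrac{n+1}2-l .$$
We use only these supports, their subsets, and real twists of them. In particular, the members of $\chi$ are distinct.

The *exponent* $e(\pi)$ is the real number for which $\pi|\det|^{-e(\pi)}$ is unitary. It is the mean of all entries of all the $A_\sigma(\pi)$. Unitarity gives
$$A_{\bar\sigma}(\pi)=2e(\pi)-A_\sigma(\pi).\tag{3}$$

A *segment of type $(a,m)$* is a set $\Delta=\{\pi,\pi|\det|,\dots,\pi|\det|^{m-1}\}$ with $\pi$ cuspidal on $G_a$. By [MW], segments index the twists $\Pi_\Delta$ of discrete automorphic representations, and each occurs once. For $m\ge2$, the local components of $\Pi_\Delta$ are not generic. Put
$$\mathcal L_\Delta=\Pi_\Delta\otimes\mathbb C[\log|\det|]\subset\mathcal A_\Delta .$$

A *segmentation* $S$ of $\chi$ is a partition of $\chi$ into segments $\Delta_1,\dots,\Delta_k$. We list them by decreasing exponent, breaking ties by decreasing $\max A_{\sigma_0}$. Writing $\times$ for normalized induction, put
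$$I_S=\mathcal L_{\Delta_1}\times\dots\times\mathcal L_{\Delta_k}.$$

### 2.3. Franke's filtration

An ordered partition $(\chi_1,\dots,\chi_l)$ of $\chi$ determines a component of a constant term,
$$C_{\chi_1,\dots,\chi_l}:\mathcal A_\chi\to\mathcal A_{\chi_1}\times\dots\times\mathcal A_{\chi_l}.$$
These maps are transitive. Let $\lambda\in\mathbb R^n$ be the vector whose entries in the $i$th block all equal the exponent of $\chi_i$. Let $\lambda_+$ be the nearest weakly decreasing vector. The *height* of the partition is $\langle\lambda_+,\rho\rangle$. Let $\mathcal A^{\le t}_\chi$ be the common kernel of all components of height $>t$. This is a finite filtration.

Given a segmentation $S$, merge its segments of equal exponent. Let $C_S$ and $t(S)$ be the constant term component and the height of the resulting ordered partition.

**Theorem 2.1** (Franke). *Eisenstein series identify $I_S$ with the almost square-integrable forms in the target of $C_S$. The maps $C_S$ induce isomorphisms*
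$$\mathcal A_\chi^{\le t}/\mathcal A_\chi^{<t}\cong\bigoplus_{t(S)=t}I_S .$$

This is [F1, Theorem 14], in the formulation of [LS, Theorems 3.2 and 3.3], combined with [MW]. The general statement involves Weyl group invariants. Here the segments are distinct, so the Weyl group permutes their orderings freely, and taking invariants amounts to choosing one ordering.

### 2.4. Homology of the pieces

Let $\delta_P$ be the modulus character. Write $V_1*\dots*V_k$ for the normalized induction of $\delta_P^{1/2}\otimes V_1\otimes\dots\otimes V_k$.

Let $\mathcal A_\chi\subset\mathcal A_n^0$. A segmentation $S$ of $\chi$ determines a sorted shuffle $(\mathbf n,w)$ as follows. List $A_\sigma(\Delta_1)$ in decreasing order, then $A_\sigma(\Delta_2)$, and so on. The resulting list is $\rho_{w_\sigma(1)},\dots,\rho_{w_\sigma(n)}$.

**Lemma 2.2.**

(a) *Define $\Pi_i'$ by $\bigotimes_i\Pi'_i=\delta_P^{1/2}\otimes\bigotimes_i\Pi_{\Delta_i}^\vee$. Then*
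$$\mathcal H^q(I_S)=\bigoplus_{j_1+\dots+j_k=q-k-\ell(w)}H^{j_1}(\mathfrak g^1_{n_1},K_{n_1};\Pi'_1\otimes V_{w,1})\circ\dots\circ H^{j_k}(\mathfrak g^1_{n_k},K_{n_k};\Pi'_k\otimes V_{w,k}).$$

(b) *Let each $V_i$ be a summand of $\mathcal A^0_{n_i}$, or a subquotient of it filtered by modules $I_S$. Then*
$$\mathcal H^*(V_1*\dots*V_k)=\mathcal H^*(V_1)\circ\dots\circ\mathcal H^*(V_k).$$
*This comes from a quasi-isomorphism natural in the $V_i$. It is linear over $H^*(\mathfrak g_n,K_n)$, which acts on the right side by restriction to the Levi subgroup.*

*Proof.* This is the computation of [BW, III.3.3]. Write $P=MN$. By Poincaré duality and Shapiro's lemma, the chains of the normalized induction of $V$ are the $(\operatorname{Lie}P,K_M)$-chains of $\delta_P^{-1/2}V$, induced at the finite places.

By Kostant's theorem, $H_j(\operatorname{Lie}N)$ is the sum of the duals of $\bigotimes_iV_{w,i}$ over the shuffles with $\ell(w)=j$. These have distinct infinitesimal characters. So by Wigner's lemma only one of them contributes to the Hochschild–Serre spectral sequence.

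In (b) this is $w=1$, so the inclusion $\operatorname{Lie}M\subset\operatorname{Lie}P$ gives the required quasi-isomorphism. In (a) it is the shuffle of $S$. The further shift by $k$ arises because the Lie algebra homology $H_*(\mathbb R;\mathbb C[x])$ is $\mathbb C$, in degree one. ∎

**Lemma 2.3.** *Suppose $\Delta_i$ has type $(a,m)$ with $a\ge2$, and its factor in Lemma 2.2(a) is nonzero in degree $j$. Then $1+j\ge am+u$. Moreover, $1+j=am$ is possible only in these cases:*

- *$u=0$ and $(a,m)=(2,1)$;*
- *$F=\mathbb Q$ and $(a,m)=(3,1)$ or $(2,2)$.*

*Proof.* The members of $\Delta_i$ are essentially tempered at infinity [Cl, Lemme 4.9]. So, up to twist, an archimedean component of $\Pi_{\Delta_i}$ is a Vogan–Zuckerman module with Levi subgroup

- $\mathrm{GL}_m(\mathbb C)^{\lfloor a/2\rfloor}\times\mathrm{GL}_m(\mathbb R)^{a-2\lfloor a/2\rfloor}$ at a real place;
- $\mathrm{GL}_m(\mathbb C)^a$ at a complex place.

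By [VZ], its cohomology starts at half the difference of the dimensions of the symmetric spaces of the group and the Levi subgroup. This degree is, respectively,
$$R_{\mathbb R}=\lfloor a^2/4\rfloor m^2-\lfloor a/2\rfloor\tbinom m2,\qquad R_{\mathbb C}=\tbinom a2m^2 .$$
Hence $j\ge rR_{\mathbb R}+sR_{\mathbb C}$.

The number $1+R_{\mathbb C}-am$ equals $(m-1)^2$ for $a=2$, and is positive for $a\ge3$. The number $1+R_{\mathbb R}-am$ equals $(m-1)(m-2)/2$ for $a=2$, equals $(m-1)(3m-2)/2$ for $a=3$, and is positive for $a\ge4$. Each of the other $u$ places contributes at least $1$ to $j$. ∎

## 3. Proof of Theorem A and Corollary B

The following fact is known [BM]; we include the short proof.

**Lemma 3.1.** *An irreducible smooth representation of $\mathrm{GL}_a(F_{\mathfrak p})$ is generic if its restriction to $\mathrm{GL}_a(\mathcal O_{\mathfrak p})$ contains a twist of $\mathrm{St}_a(\kappa)$ by a character of the determinant.*

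*Proof.* After twisting, the representation contains $\mathrm{St}_a(\kappa)$, so it has an Iwahori-fixed vector. It is therefore a constituent of an unramified principal series. That principal series contains $\mathrm{St}_a(\kappa)$ exactly once, because $\mathrm{Ind}_{B(\kappa)}^{\mathrm{GL}_a(\kappa)}1$ does.

By [Ze, Theorem 9.7], the generic constituent is parabolically induced from unramified twists of special representations. Its vectors of level $\mathfrak p$ form the parabolic induction of the Steinberg representation of a Levi subgroup of $\mathrm{GL}_a(\kappa)$. This contains $\mathrm{St}_a(\kappa)$. So the unique copy lies in the generic constituent. ∎

*Proof of Theorem A.* By Chevalley's theorem [Ch], each $\epsilon$ extends to a smooth character $\tilde\epsilon$ of $\hat{\mathcal O}^\times$; we take $\tilde 1=1$. For a smooth $G_a(\mathbb A_f)$-module $W$, put
$$\Phi_\epsilon(W)=\big(W\otimes\mathrm{St}_a(\kappa)\otimes\tilde\epsilon(\det)\big)^{G_a(\hat{\mathcal O})}.$$
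This functor is exact. The invariants of $\mathrm{St}_{a+b}(\kappa)$ under the unipotent radical of $P_{(a,b)}$ are $\mathrm{St}_a(\kappa)\otimes\mathrm{St}_b(\kappa)$. So the Iwasawa decomposition and Frobenius reciprocity give
$$\Phi_\epsilon(W_1\circ W_2)=\Phi_\epsilon(W_1)\otimes\Phi_\epsilon(W_2).$$

By Lemmas 2.2(a) and 3.1, $\Phi_\epsilon\mathcal H^*(I_S)=0$ unless every segment of $S$ is a singleton. Each $\chi$ has exactly one such segmentation $S(\chi)$. The long exact sequences of Franke's filtration therefore give
$$\Phi_\epsilon\mathcal H^*(\mathcal A_\chi)\cong\Phi_\epsilon\mathcal H^*(I_{S(\chi)}).$$
Summing over $\chi$ amounts to summing over sorted shuffles and over a cuspidal representation for each block. Hence
$$\Phi_\epsilon\mathcal H^*(\mathcal A^0_n)\cong\bigoplus_{(\mathbf n,w)\text{ sorted}}\ \bigotimes_{i=1}^k\ \bigoplus_{\mathfrak c_i}H^*_{\rm cusp}\big(\mathrm{GL}(L_{n_i,\mathfrak c_i});V_{w,i}\otimes\mathrm{St}_{n_i}(\kappa)\otimes\epsilon(\det)\big),\tag{4}$$
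where degrees on the right are raised by $k+\ell(w)$.

By (2), the left side in degree $q$ is the dual of
$$\bigoplus_{\mathfrak c}H_{q-n}\big(\mathrm{GL}(L_{n,\mathfrak c});\mathrm{St}_n(F)\otimes\mathrm{St}_n(\kappa)\otimes\epsilon^{-1}(\det)\big).$$
Let $\eta$ be a character of the class group. Multiplication by $\eta(\det)$ commutes with constant terms and Eisenstein series, and hence with (4). It acts by $\eta(\mathfrak c)$ on the left and by $\eta(\mathfrak c_1\cdots\mathfrak c_k)$ on the right. So the part with $\mathfrak c=1$ corresponds to the part with $\mathfrak c_1\cdots\mathfrak c_k=1$.

Now sum these parts over all $\epsilon$ with $\epsilon^n=1$. By Shapiro's lemma, the left side becomes the dual of
$$H_{q-n}\big(\mathcal O^\times\cdot\mathrm{SL}_n(\mathcal O);\mathrm{St}_n(F)\otimes\mathrm{St}_n(\kappa)\big).$$
Scalars act trivially on the coefficients. By the Künneth formula and Borel–Serre duality, the Poincaré series is $z^n(1+z)^u\sum_i m_n(i)z^i$. ∎

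*Proof of Corollary B.* (1) Each $Z_a$ is $(1+z)^u$ times a polynomial with nonnegative coefficients, because $\mathfrak g_a^1$ has a split central factor $\mathbb R^u$. The terms with $\mathbf n=(1^n)$ and $w=1$ sum to $h^{n-1}(1+z)^{nu}$. It suffices to show that every other term is divisible by $z^u$.

If some $n_i\ge2$, this follows from Lemma 2.3. Otherwise $\mathbf n=(1^n)$ and $w\ne1$. If the term is nonzero, then by (3) the function $w_\sigma+w_{\bar\sigma}$ is independent of $\sigma$. Suppose $w_\sigma=w_{\bar\sigma}=1$ for one $\sigma$. Then $w_\tau(l)+w_{\bar\tau}(l)=2l$ for all $\tau$ and $l$, which forces $w=1$ by induction on $l$. So every archimedean place contributes an inversion, and $\ell(w)>u$.

(3) By Lemma 2.3, only terms with $w=1$ and all $n_i\le2$ contribute to $z^0$. We have $Z_1=\delta_{\epsilon,1}$ for trivial $V$. The action of the centre shows that $\beta(\mathfrak c,\epsilon)=0$ unless $\epsilon^2=1$. Summing the geometric series gives the formula.

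(2) For trivial $V$ we have
$$Z_1=\delta_{\epsilon,1},\quad Z_2=gz,\quad Z_3=\delta_{\epsilon,1}\beta_3(z^2+z^3),\quad Z_4=\beta_4(z^4+z^5).$$
In even rank the two signs give the same answer, because $\pi_\infty\cong\pi_\infty\otimes\mathrm{sgn}$. Blocks of size $a\ge5$ affect only the powers $z^i$ with $i\ge2$, since $1+\lfloor a^2/4\rfloor-a\ge2$. So the terms with $w=1$ give the stated formulas.

It remains to exclude a contribution to $z^1$ with $\ell(w)=1$. Such a term has all $n_i\le3$, and $w$ is a transposition across two adjacent blocks. Since $w$ is sorted, one of these blocks has size $2$ or $3$. Its $V_{w,i}$ is the standard representation or its dual. In size $2$, the matrix $-1$ acts on the coefficients by $-1$, so the cohomology vanishes. In size $3$, condition (3) fails, so the cuspidal cohomology vanishes. ∎

## 4. Top degree: reduction to a single segment

**Lemma 4.1.** *Let $\chi=\chi'\sqcup\chi''$, with $e(\pi')>e(\pi'')$ for all $\pi'\in\chi'$ and $\pi''\in\chi''$. Suppose no segment in $\chi$ meets both parts. Then $C_{\chi',\chi''}:\mathcal A_\chi\to\mathcal A_{\chi'}\times\mathcal A_{\chi''}$ is an isomorphism.*

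*Proof.* Take ordered partitions of $\chi'$ and $\chi''$, with exponent vectors $\lambda'$ and $\lambda''$. The entries of $\lambda'_+$ are averages of entries of $\lambda'$, and likewise for $\lambda''_+$. So $(\lambda'_+,\lambda''_+)$ is weakly decreasing, and hence equals $(\lambda',\lambda'')_+$.

Thus the height of the concatenated partition is the sum of the two heights plus a constant depending only on $\chi'$ and $\chi''$. Give the target the tensor product filtration, shifted by this constant. By transitivity of constant terms, $C_{\chi',\chi''}$ is filtered.

Every segmentation of $\chi$ has the form $S=S'\sqcup S''$, and $C_S=(C_{S'}\times C_{S''})\,C_{\chi',\chi''}$. By Theorem 2.1, the associated graded map is an isomorphism. ∎

Now let $\mathcal A_\chi\subset\mathcal A^0_n$. For disjoint nonempty subsets $\alpha,\beta\subset\chi$, put
$$\operatorname{inv}(\alpha,\beta)=\#\{(\sigma,x,y):x\in A_\sigma(\alpha),\ y\in A_\sigma(\beta),\ x<y\}.$$
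Write $\alpha\succ\beta$ if this number is zero. The relation $\succ$ is transitive. Say that $\alpha$ and $\beta$ *interlace* if neither $\alpha\succ\beta$ nor $\beta\succ\alpha$. The shuffle of a segmentation satisfies
$$\ell(w)=\sum_{i<j}\operatorname{inv}(\Delta_i,\Delta_j).$$

If $\Delta$ has type $(a,m)$, then $A_\sigma(\Delta)$ is a disjoint union of $a$ runs of $m$ consecutive entries of $\rho$. Each member of $\Delta$ has one entry in each run. Of two disjoint runs, one lies entirely above the other. So for disjoint segments $\Delta,\Delta'$ of lengths $m,m'$,
$$\operatorname{inv}(\Delta,\Delta')=mm'\operatorname{inv}(\pi,\pi')\qquad\text{for all }\pi\in\Delta,\ \pi'\in\Delta'.\tag{5}$$

The maximal segments partition $\chi$. Form a graph on them by joining those that interlace. Call $\chi$ *connected* if this graph is connected.

**Lemma 4.2.** *If $\chi$ is connected and is not a single segment, then $\mathcal H^n(\mathcal A_\chi)=0$.*

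*Proof.* Let $S$ be any segmentation, with segments $\Delta_i$ of type $(a_i,m_i)$ for $1\le i\le k$. Then $k\ge2$. By (5), if two maximal segments interlace, every subsegment of one interlaces every subsegment of the other. Since there are at least two maximal segments, the interlacing graph on the $\Delta_i$ is connected.

Choose a spanning tree of this graph. By (5), each of its $k-1$ edges $ij$ contributes at least
$$m_im_j\ge1+(m_i-1)+(m_j-1)$$
to $\ell(w)$. Every vertex lies on an edge, so
$$\ell(w)\ge k-1+\sum_i(m_i-1).$$

Suppose $\mathcal H^q(I_S)\ne0$. By Lemma 2.2(a),
$$q=\ell(w)+\sum_i(1+j_i)\ge k-1+\sum_i(m_i+j_i).$$
We have $m_i+j_i\ge a_im_i$: this is trivial for $a_i=1$, and follows from Lemma 2.3 otherwise. Hence $q\ge n+k-1>n$. Now apply Theorem 2.1. ∎

For general $\chi$, the connected components are totally ordered by $\succ$. Indeed, suppose $\Delta'$ and $\Delta''$ interlace and $\Delta$ lies in another component. Then $\Delta$ is comparable with both. It lies on the same side of both, since otherwise transitivity would make $\Delta'$ and $\Delta''$ comparable.

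So $\chi=\chi_1\sqcup\dots\sqcup\chi_k$, with each $\chi_i$ connected and $\chi_1\succ\dots\succ\chi_k$. For every $\sigma$, the set $A_\sigma(\chi_i)$ is the $i$th consecutive block of $\rho$. Removing the twist $\delta_P^{1/2}$ turns $\chi_i$ into a support $\chi^0_i$ of $\mathcal A^0_{n_i}$. Lemma 4.1 gives
$$\mathcal A_\chi\cong\mathcal A_{\chi_1^0}*\dots*\mathcal A_{\chi_k^0}.$$
By (2), the $i$th factor has no $\mathcal H^q$ for $q<n_i$. So Lemma 2.2(b) gives
$$\mathcal H^n(\mathcal A_\chi)\cong\mathcal H^{n_1}(\mathcal A_{\chi^0_1})\circ\dots\circ\mathcal H^{n_k}(\mathcal A_{\chi^0_k}).\tag{6}$$

## 5. Single segments

Let $\Delta$ have type $(a,m)$, with $n=am$ and $\mathcal A_\Delta\subset\mathcal A_n^0$.

### 5.1. The case $a\ge2$

**Proposition 5.1.** *The sum of the $\mathcal H^n(\mathcal A_\Delta)$ over all such segments with $a\ge2$ is $\mathcal C_n$ when $\mathcal C_n$ is a letter, and is zero otherwise.*

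*Proof.* If $m=1$, then $\mathcal A_\Delta=\mathcal L_\Delta$. By Lemma 2.2(a), these supports give the cuspidal cohomology in degree $n-1$. By Lemma 2.3, this vanishes unless $\mathcal C_n$ is a letter.

Let $m\ge2$. Two disjoint subsegments of $\Delta$ interlace, since both meet each of the $a\ge2$ runs. So every segmentation $S$ with at least two segments has $\ell(w)>0$, and $H_n(I_S)=0$ by Lemmas 2.2 and 2.3. Hence
$$H_n(\mathcal L_\Delta)\to H_n(\mathcal A_\Delta)\tag{7}$$
is onto. By Lemma 2.3, its source vanishes unless $F=\mathbb Q$ and $a=m=2$. We show that (7) is zero in this last case (compare [RS]).

Write $\Delta=\{\pi|\det|^{1/2},\pi|\det|^{-1/2}\}$ with $\pi$ unitary. Let $I=\pi|\det|^{1/2}\times\pi|\det|^{-1/2}$, and let $S$ be the segmentation into singletons. Twist the two factors further by $|\det|^{s_1}$ and $|\det|^{s_2}$. The Eisenstein series $E$ has a simple pole along $s_1=s_2$, with residue $\Pi_\Delta$.

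The Taylor coefficients of $(s_1-s_2)E$ at the origin define a module map $I_S\to\mathcal A_\Delta$. On the submodule $I\otimes\mathbb C[\log|\det|]$, it is the residue map onto $\mathcal L_\Delta$. Since $H_4(I_S)=0$, it suffices to prove that the residue map is onto on $H_4$.

The residue map is onto at the finite places. So we need surjectivity of
$$H_3(\mathfrak g_4^1,K_4;I_\infty)\to H_3(\mathfrak g^1_4,K_4;\Pi_{\Delta,\infty}).$$
The representation $I_\infty$ is the endpoint of a complementary series, so all its constituents are unitary [Mi]. None is one-dimensional, because the discrete series $\pi_\infty$ has no $\mathrm{SO}(2)$-fixed vector. An infinite-dimensional irreducible unitary representation of $\mathrm{GL}_4(\mathbb R)$ has no (co)homology below degree $3$ [VZ]. So the kernel of $I_\infty\to\Pi_{\Delta,\infty}$ has $H_2=0$, which gives the surjectivity. ∎

### 5.2. The case $a=1$

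Here $\Delta=\{\eta|\cdot|^{\rho_l}:1\le l\le n\}$ for a Hecke character $\eta$ of finite order. Write $\mathcal E_n=\mathcal A_\Delta$ and $\mathcal L_n=\mathcal L_\Delta$. Segmentations are compositions $\mathbf n$ of $n$. We have
$$C_{\mathbf n}:\mathcal E_n\to\mathcal E_{\mathbf n}:=\mathcal E_{n_1}*\dots*\mathcal E_{n_k},\qquad I_{\mathbf n}=\mathcal L_{n_1}*\dots*\mathcal L_{n_k}\subset\mathcal E_{\mathbf n}.$$

**Proposition 5.2.** *If $\eta_\infty\ne1$, then $\mathcal H^n(\mathcal E_n)=0$. If $\eta_\infty=1$, then the dual of $C_{(1^n)}$ induces an isomorphism $\eta^{-1}\mathbf S_n\cong\mathcal H^n(\mathcal E_n)$.*

*Proof.* We use the cohomology of the compact duals [Bo, §10]. The algebra $\Lambda_b=H^*(\mathfrak g_b^1,K_b)$ is an exterior algebra. It has $u$ generators of degree one. It also has one generator of degree $2i-1$ for each archimedean place and each $2\le i\le b$, where $i$ must be odd at a real place.

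The generators are alternated traces. Restriction $\Lambda_{b+c}\to\Lambda_b\otimes\Lambda_c$ sends a generator $\xi$ to $\xi\otimes1+1\otimes\xi$, where absent generators are read as zero.

If $\eta_\infty\ne1$, every class in $H^*(\mathfrak g^1_b,K_b;\eta_\infty(\det))$ is a multiple of an Euler class, and so has degree at least $b$. Then $\mathcal H^q(I_{\mathbf n})=0$ for $q<n+k$, which proves the first claim. If $\eta_\infty=1$, we twist and assume $\eta=1$.

*Step 1: filtering by the number of parts.* The height $t(\mathbf n)$ increases strictly under refinement. By Theorem 2.1, $I_{\mathbf n}$ is the common kernel in $\mathcal E_{\mathbf n}$ of the constant term maps to all proper refinements of $\mathbf n$.

Let $f\in I_{\mathbf n}$. Theorem 2.1 gives a *lift* $\phi\in\mathcal E_n$ with $C_{\mathbf n}\phi=f$, and with $C_{\mathbf m}\phi=0$ for all $\mathbf m\neq\mathbf n$ such that $t(\mathbf m)\ge t(\mathbf n)$.

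Call $\mathbf m$ *bad* if $\mathbf n$ does not refine it. Refinements of bad compositions are bad. Choose a bad $\mathbf m$ of maximal height with $C_{\mathbf m}\phi\ne0$. Then $C_{\mathbf m}\phi\in I_{\mathbf m}$, and we subtract a lift of it from $\phi$. After finitely many steps, $C_{\mathbf n}\phi=f$ and $C_{\mathbf m}\phi=0$ for all bad $\mathbf m$.

Let $\mathrm{Fil}_k$ be the common kernel of the $C_{\mathbf m}$ with more than $k$ parts. We have shown that
$$\mathrm{Fil}_k/\mathrm{Fil}_{k-1}\cong\bigoplus_{\mathbf n\text{ with }k\text{ parts}}I_{\mathbf n}.$$
Give $\mathcal E_{\mathbf n}$ the tensor product filtration. Then $C_{\mathbf n}$ is filtered, and on graded pieces it is the projection onto the refinements of $\mathbf n$. We obtain a spectral sequence
$$E_1=\bigoplus_{\mathbf n}J_{\mathbf n}\otimes\Lambda_{\mathbf n}\ \Longrightarrow\ \mathcal H^*(\mathcal E_n),\qquad\Lambda_{\mathbf n}=\Lambda_{n_1}\otimes\dots\otimes\Lambda_{n_k}.$$
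Here $\Lambda^j_{\mathbf n}$ has total degree $k+j$, and $d_i$ raises $k$ by $i$.

*Step 2: the differential $d_1$.* Consider the component $\Lambda_n\to J_{(b,c)}\otimes\Lambda_b\otimes\Lambda_c$. It is $G_n(\mathbb A_f)$-equivariant, so it lands in the constant functions. It preserves $j$ and is linear for the right action of $H^*(\mathfrak g_n,K_n)$. It is therefore a scalar multiple of restriction.

Apply this to the factors of $\mathcal E_{\mathbf n}$, using $C_{\mathbf n}$ and Lemma 2.2(b). It follows that $d_1$ has components $\mathbf n\to\mathbf m$ only when $\mathbf m$ splits one part of $\mathbf n$ in two. Each component is a scalar $\theta_{\mathbf n,\mathbf m}$ times (inclusion $\otimes$ restriction).

We claim that all these scalars are nonzero. By induction on $n$, this holds for $\mathbf n\ne(n)$. The relation $d_1^2=0$ then shows that the $\theta_{(n),\mathbf m}$ are either all zero or all nonzero. If they were all zero, the class $1\in\Lambda_n$ would survive, since terms with $k\ge3$ have total degree at least $3$. Then $\mathcal H^1(\mathcal E_n)\neq0$, which contradicts (2) for $n\ge2$.

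*Step 3: splitting the complex.* For each finite place $v$, the representation $C^\infty(B(F_v)\backslash G_n(F_v))$ has finite length and is multiplicity-free [BW, X.4]. Its lattice of subrepresentations is therefore finite and distributive. So it has a basis, containing the constant function $1$, such that each subrepresentation is spanned by a subset of the basis.

Taking the restricted tensor product gives a basis of $J_{(1^n)}$ such that each $J_{\mathbf n}$ is spanned by a subset. The intersection $J_{\mathbf n}\cap J_{\mathbf m}$ is the space attached to the finest common coarsening. So each basis vector has a composition $\mathbf b=(b_1,\dots,b_l)$ such that it lies in $J_{\mathbf n}$ exactly when $\mathbf n$ refines $\mathbf b$.

As a complex of vector spaces, $E_1$ is thus a direct sum, over basis vectors, of the cubes $\bigoplus_{\mathbf n\text{ refines }\mathbf b}\Lambda_{\mathbf n}$. The scalars $\theta$ are nonzero and all squares anticommute, so rescaling the vertices turns them into the standard signs. Such a cube is then $\mathcal B_{b_1}\otimes\dots\otimes\mathcal B_{b_l}$. Here $\mathcal B_b$ is the dual of the weight $b$ part of the reduced bar complex of the algebra
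$$\mathcal R=\bigoplus_{b\ge0}\Lambda_b^*,\qquad \Lambda_0=\mathbb C,$$
whose product is dual to restriction.

*Step 4: a vanishing line.* Let $y\in\mathcal R$ be the generator of weight $1$ and degree $0$. It is central. It is not a zero divisor, because $\Lambda_b\to\Lambda_{b-1}$ is onto. The weight $b\geq 1$ part of $\mathcal R/y$ lies in degrees at least $2b-1$.

So a class of weight $b$ and degree $j$ in $\mathrm{Tor}^{\mathcal R/y}_k(\mathbb C,\mathbb C)$ has $k+j\ge2b$. Also, $\mathrm{Tor}^{\mathcal R}(\mathcal R/y,\mathbb C)$ is spanned by $1$ and one class with $(k,j,b)=(1,0,1)$. By the change-of-rings spectral sequence, $\mathcal B_b$ has no cohomology in total degree less than $2b-1$.

Since $2b-1>b$ for $b\ge2$, only basis vectors with $\mathbf b=(1^n)$ contribute to $E_2$ in total degree at most $n$. They contribute exactly $\mathbf S_n$, at $(k,j)=(n,0)$. No later differential leaves this term, because $k\le n$. None reaches it, because $E_2$ vanishes in total degree $n-1$. ∎

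## 6. Proof of Theorem C and Corollary D

*Proof of Theorem C.* Sum (6) over $\chi$. By Lemma 4.2, only supports whose components are single segments contribute. By Propositions 5.1 and 5.2, the factors are then letters.

Conversely, take a sequence of character segments and cuspidal representations of rank at least two, placed in consecutive blocks of $\rho$. They are the components of their union exactly when no two of them merge into a longer segment. Such a merger happens exactly for adjacent character segments with the same $\eta$. So the sum runs over reduced words.

Constant terms commute with multiplication by $\eta(\det)$, and the isomorphisms of Proposition 5.2 are twists of one another. This gives the last assertion. ∎

**Passing to $\mathrm{SL}_n$.** Let $\Gamma=\mathrm{SL}_n(F)\cap U'$, with $U'\subset G_n(\mathbb A_f)$ compact open. The group $E=F^\times\cap U'$ has finite index in $\mathcal O^\times$. By [Ch], there is an open subgroup $U_1\subset\hat{\mathcal O}^\times$ such that every element of $U_1\cap F^\times$ is an $n$th power in $E$. Put $U=\{g\in U':\det g\in U_1\}$.

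Then $G_n(F)\cap U$ is the product of $\Gamma$ and a group of scalars. Scalars act trivially on $\mathcal T_n$. So by (2), $H^\nu(\Gamma)^*$ is the summand of $\mathcal M_n^U$ on the identity component. The functions $\eta(\det)$ separate the components, so Theorem C determines this summand.

*Proof of Corollary D.* (1) Let $\mathcal F_P$ be the space of functions on $P(F)\backslash G_n(\mathbb A_f)$ that are right invariant under some open subgroup. By strong approximation, $\mathcal F_P$ is the direct sum of the representations $\eta_1(\det)\circ\dots\circ\eta_k(\det)$ induced from $P$.

For $u>0$, all letters are of the first kind. By exactness of induction, Theorem C then reads
$$\mathcal M_n\cong\mathcal F_B\Big/\sum_{P\supsetneq B}\mathcal F_P .$$
The $U$-invariants of the right side are $\bigoplus_x\tilde H^{n-2}(\Gamma_x\backslash\mathcal T_n)$. So the two sides of (1) have the same dimension.

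For injectivity, we may pass to a small level $U$ by transfer. Equation (6) and Proposition 5.2 show that the constant term along $B$ is injective on $H_n(\mathcal A^0_n)$. This constant term computes restriction to the Borel–Serre faces of the Borel subgroups.

Under duality, an apartment class is represented by a flat. Its closure meets the face of each of its $n!$ chambers transversally in one point, and meets no other Borel face. So this restriction is the map sending an apartment to the signed sum of its chambers, which is (1). Hence (1) is injective.

Finally, $\mathrm{SL}_n(\mathcal O)\backslash\mathcal T_n$ is the join of $n-1$ copies of the class group [CFP]. Its top reduced homology has dimension $(h-1)^{n-1}$.

(2) Let $U$ be the principal level $p$ subgroup. Then $Y_U$ has $d$ components, each with group $\Gamma_n(p)$. The assignment $W\mapsto\dim W^U\,x^n/[n]!$ is multiplicative for $\circ$.

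Exactly $d$ characters $\eta$ contribute, and for them $\dim(\eta\mathbf S_m)^U=p^{\binom m2}$. By the $q$-binomial theorem, the series $\Sigma=\sum_{m\ge0}p^{\binom m2}x^m/[m]!$ has inverse $\sum_{m\ge0}(-x)^m/[m]!$. Also $\dim\mathcal C_a^U=d\gamma_a$ for $a=2,3$, since $\gamma_2$ is twice the genus of $X(p)$.

By the usual formula for a free product, the generating series of reduced words is the inverse of
$$1+d(\Sigma^{-1}-1)-d\gamma_2\frac{x^2}{[2]!}-d\gamma_3\frac{x^3}{[3]!}.$$

(3) Let $U_0\subset G_n(\hat{\mathbb Z})$ be the stabilizer of a line mod $p$. By Shapiro's lemma,
$$H^\nu(\Gamma_{0,n}(p))^*=\bigoplus_\epsilon\big(\mathcal M_n\otimes\tilde\epsilon(\det)\big)^{U_0}.$$
A parabolic subgroup over $\mathbb F_p$ has one orbit on lines for each of its blocks. By Mackey's formula, a word contributes only if, after twisting by $\tilde\epsilon$, one letter has invariants of level $U_0$ and all the others have invariants of level one.

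A letter $\eta\mathbf S_m$ has invariants of level $U_0$ only if $\epsilon=1$, $\eta=1$ and $m\le2$. At level one it also needs $m=1$. The letters $\mathcal C_2$ and $\mathcal C_3$ have no invariants of level one, since $\mathrm{SL}_2(\mathbb Z)$ and $\mathrm{SL}_3(\mathbb Z)$ are rationally acyclic. As $\mathbf S_1$ cannot be adjacent to itself, the total rank is at most $1+3+1=5$. ∎
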